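\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\parskip\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\eps{\varepsilon}
\def\th{\vartheta}
\def\d{\,\mathrm{d}}

\begin{document}
\title{Rigidity and condensation in the Lieb--Liniger gas:\\ Haldane's exponent at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $N$ bosons on a circle, at fixed density, with a repulsive delta interaction. We ask how many particles of the ground state are condensed. We show that at every coupling the answer is $N^{1-1/(2K)}$ up to constant factors, where $K$ is the Luttinger parameter. We also show that the one-body density matrix is at most $C|x|^{-1/(2K)}$, uniformly in $N$. In particular, there is no Bose--Einstein condensation. The exponent was predicted by Haldane in 1981, and was known for impenetrable bosons. The upper bounds come from a quantitative form of the rigidity argument of Ghosh and Peres: a linear statistic of $N-1$ particles reveals where the remaining one is.
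\end{abstract}

\section{Introduction}
\label{intro}
A state of $N$ bosons on the circle $\T=\R/L\Z$ is a symmetric function $\Omega\in L^2(\T^N)$ of norm one. We will consider states which are continuous, non-negative and invariant under simultaneous translation of all the particles. Such a state defines a point process with density $\Omega^2$ and intensity $\rho=N/L$, whose expectation we denote by $\E$. Its \textbf{one-body density matrix} is the convolution operator with kernel
\[ g(x)=N\int_{\T^{N-1}}\Omega(x,Y)\,\Omega(0,Y)\d Y . \]
The eigenvalues of this operator add up to $N$, and the largest one is
\[ N_0=\int_{\T}g(x)\d x . \]
This is the \textbf{number of condensed particles}. Bose--Einstein condensation means that $N_0$ is of order $N$ when $N\to\infty$ with $\rho$ fixed.

The basic model of interacting bosons in one dimension is that of Lieb and Liniger \cite{LL},
\begin{equation}
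\label{ham}
H=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+2c\sum_{i<j}\delta(x_i-x_j),\qquad c>0 .
\end{equation}
The question of this paper is the following: how large is $N_0$ in the ground state of $H$?

At the two ends of the range of couplings the answer is classical. For $c=0$ the ground state is constant and $N_0=N$. For $c=\infty$ the particles are distributed as the eigenvalues of a Haar unitary matrix, $g$ is a Toeplitz determinant, and $N_0$ is of order $\sqrt N$ by the work of Lenard \cite{Le} and Widom \cite{Wi}. For $0<c<\infty$, Haldane \cite{Ha} predicted that $g$ decays like $|x|^{-1/(2K)}$, so that $N_0$ should be of order $N^{1-1/(2K)}$.

The \textbf{Luttinger parameter} $K$ is defined as follows. Put $\th(x)=2\arctan(x/c)$. There is a unique $q>0$ for which the solution $Z$ of Lieb's integral equation
\begin{equation}
\label{lieb}
Z(x)-\frac1{2\pi}\int_{-q}^q\th'(x-y)Z(y)\d y=1\qquad\text{satisfies}\qquad \frac1{2\pi}\int_{-q}^qZ=\rho .
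\end{equation}
We set $K=Z(q)^2$, which is larger than $1$. The number $v=2\pi\rho/K$ is the speed of sound.

In Theorems \ref{decay} and \ref{cond}, $\Omega$ is the ground state of (\ref{ham}), the numbers $c,\rho\in(0,\infty)$ are arbitrary, $L=N/\rho$, and $C$ depends only on $c$ and $\rho$.

\begin{theorem}
\label{decay}
For all $N\ge2$ and $|x|\le L/2$,
\[ g(x)\le C\,(1+|x|)^{-1/(2K)} . \]
\end{theorem}

\begin{theorem}
\label{cond}
For all $N\ge2$,
\[ C^{-1}N^{1-1/(2K)}\le N_0\le C\,N^{1-1/(2K)} . \]
\end{theorem}

Our starting point is that $g(x)/\rho$ is the Hellinger affinity between two probability measures. These are the laws of the other $N-1$ particles given a particle at $0$, and given a particle at $x$. Thus $g(x)$ is small exactly when the other particles can tell which of the two locations is occupied.

Ghosh and Peres \cite{GP} proved a statement of this kind for the Ginibre ensemble and the zeroes of the Gaussian entire function: the points outside a disk determine the number of points inside. Their idea is to exhibit a linear statistic, with a logarithmic profile, whose fluctuations are much smaller than the contribution of a single hidden point. We use the same idea. To reach the correct exponent we need exponential moments of the statistic with the optimal variance, for a process with no determinantal or Gaussian structure. It turns out that one inequality is enough. Write $\zeta_j=e^{2\pi ix_j/L}$.

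\begin{definition}
\label{landau}
A state satisfies the \textbf{Landau condition} with constants $K,B>0$ if, for every $n\ge1$ and every symmetric polynomial $G(\zeta_1,\dots,\zeta_N)$ which is homogeneous of degree $n$,
\begin{equation}
\label{L}
\frac{Nn}{K}\Big(1-\frac{Bn}{N}\Big)\,\E|G|^2\le\E\sum_{j=1}^N\Big|\zeta_j\frac{\partial G}{\partial\zeta_j}\Big|^2 .
\end{equation}
\end{definition}

\begin{theorem}
\label{rig}
If a state satisfies the Landau condition with constants $K$ and $B$, then
\[ g(x)\le C(K,B)\,\rho\,(1+\rho|x|)^{-1/(2K)}\qquad\text{for }|x|\le L/2 . \]
\end{theorem}

Theorem \ref{rig} makes no use of integrability. For a ground state, (\ref{L}) holds if an excitation of small momentum $P$ costs an energy of at least $vP-O(P^2)$. Lieb \cite{Li} computed the elementary excitations of (\ref{ham}) in the thermodynamic limit. We need a bound for all eigenstates at finite $N$, and we prove the following.

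\begin{theorem}
\label{spec}
Let $E_0$ be the ground state energy of (\ref{ham}). There is $B=B(c,\rho)$ such that every eigenstate with energy $E$ and momentum $P=2\pi n/L$, $n\ge1$, satisfies
\[ E-E_0\ge vP\Big(1-\frac{Bn}{N}\Big). \]
\end{theorem}

We know of no earlier proof of $N_0=o(N)$ at a fixed finite coupling; see \cite{LSSY} for background. The closest general result is that of Pitaevskii and Stringari \cite{PS}. They exclude condensation in one dimension under the assumption that the static density response stays bounded at small momenta. On the integrable side, Haldane's asymptotics, with amplitudes, were derived from form factor expansions in \cite{KKMST}, \cite{SPCI} and \cite{Ko2}. These derivations rest on assumptions about the sum over all excited states, such as its convergence or the dominance of the low-lying terms. Our upper bound avoids this sum altogether.

The lower bound in Theorem \ref{cond} is closer to existing work. It needs a single term of the sum, namely the overlap of the ground states with $N$ and $N-1$ particles. The power of $N$ in this term was found in \cite{Ko1} and \cite{SPCI}, with an amplitude containing a Fredholm determinant. We give a short direct estimate, in which a positivity argument shows that the amplitude cannot degenerate at any coupling. In the language of \cite{GP}, the lower bound is a form of tolerance: at macroscopic distances, no way of locating the missing particle has a better exponent than the linear statistic.

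Theorem \ref{cond} shows that the exponent in Theorem \ref{decay} cannot be improved. We do not prove a matching lower bound for $g(x)$ when $|x|$ is much smaller than $L$, and we do not identify the amplitudes.

\section{Plan of the paper}
Section \ref{setup} states the facts about the Bethe ansatz that we quote, and Section \ref{outline} describes the argument informally. In Section \ref{reduction} we deduce Theorems \ref{decay} and \ref{cond} from Theorems \ref{rig} and \ref{spec} and an overlap estimate. Theorem \ref{rig} is proved in Section \ref{rigidity}, using a Gaussian comparison inequality whose proof is postponed to Section \ref{techproof}. Section \ref{roots} collects estimates for the Bethe roots. They are applied to the spectrum in Section \ref{spectrum} and to the overlap in Section \ref{tolerance}.

\section{Model and Setup}
\label{setup}
\subsection{The Lieb--Liniger gas}
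The operator (\ref{ham}) is defined by its quadratic form on the symmetric functions in $H^1(\T^N)$. Its ground state $\Omega_N$ is unique, continuous, positive and translation invariant.

For $\lambda\in\R^N$ put $\xi_\lambda(x)=Lx+\sum_l\th(x-\lambda_l)$. The \textbf{Bethe equations} are
\begin{equation}
\label{bethe}
\xi_\lambda(\lambda_j)=2\pi I_j,\qquad j=1,\dots,N .
\end{equation}
Their Jacobian is the Gaudin matrix
\[ \G(\lambda)_{jk}=\delta_{jk}\,\xi_\lambda'(\lambda_j)-\th'(\lambda_j-\lambda_k), \]
which is $L$ times the identity plus a weighted graph Laplacian. The left hand side of (\ref{bethe}) is therefore the gradient of a uniformly convex function \cite{YY}. Hence (\ref{bethe}) has a unique solution for every real vector $I$, and it depends smoothly on $I$ and on $1/c\in[0,\infty)$. If $I$ is strictly increasing, so is $\lambda$. We set
\[ E=\sum_j\lambda_j^2,\qquad P=\sum_j\lambda_j=\frac{2\pi}L\sum_jI_j . \]

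We use two published results. The first is the completeness theorem of Dorlas \cite{Do}.

\noindent\textbf{Completeness.} \emph{The symmetric subspace of $L^2(\T^N)$ has an orthogonal basis of eigenfunctions of $H$, indexed by the vectors $I_1<\dots<I_N$ with entries in $\Z+\frac{N+1}2$. The eigenfunction with index $I$ has energy $E$ and momentum $P$.}

The ground state has index $I^0_j=j-\frac{N+1}2$ (see \cite{LL}, or Lemma \ref{velocity} below). We denote its roots by $\mu_1<\dots<\mu_N$ and write $\xi=\xi_\mu$. The roots are symmetric about $0$. Since $\xi'\ge L$, their gaps are at most $2\pi/L$, and they lie in $J=[-\pi\rho,\pi\rho]$.

\subsection{The overlap of two ground states}
\label{ffsec}
Let $\Omega_{N-1}$ be the ground state of $N-1$ particles on the same circle, with roots $\lambda_1<\dots<\lambda_{N-1}$. Define
\[ \mathcal O_N=\sqrt N\int_{\T^{N-1}}\Omega_N(0,Y)\,\Omega_{N-1}(Y)\d Y . \]
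We will see in Lemma \ref{interlace} that no $\lambda_k$ equals a $\mu_j$. Put
\[ W(z)=\frac{\prod_k(z-\lambda_k)}{\prod_j(z-\mu_j)}=\sum_{j=1}^N\frac{r_j}{z-\mu_j},\qquad
\mathcal C(\mu,\lambda)=\frac{\prod_{j<k}(\mu_j-\mu_k)^2\prod_{j<k}(\lambda_j-\lambda_k)^2}{\prod_{j,k}(\mu_j-\lambda_k)^2}, \]
and for $1\le j,k\le N-1$ let
\[ U_{jk}=2\delta_{jk}\,\mathrm{Im}\,W(\mu_j+ic)+r_j\big(\th'(\mu_j-\mu_k)-\th'(\mu_N-\mu_k)\big). \]
The second result is the formula for the form factor of the field \cite{KKS}, in the form given by Caux, Calabrese and Slavnov \cite{CCS}. We have divided it by the Gaudin--Korepin norms \cite{Kor} of the two states.

\noindent\textbf{Form factor.} \emph{With the above notation,}
\begin{equation}
\label{ff}
\mathcal O_N^2=\frac{\prod_{j<k}\big((\mu_j-\mu_k)^2+c^2\big)}{\prod_{j<k}\big((\lambda_j-\lambda_k)^2+c^2\big)}\cdot\frac{\mathcal C(\mu,\lambda)\,(\det U)^2}{\det\G(\mu)\,\det\G(\lambda)} .
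\end{equation}
This formula is used only for the lower bound in Theorem \ref{cond}.

In Sections \ref{rigidity} and \ref{techproof}, constants depend only on $K$ and $B$. Elsewhere they depend only on $c$ and $\rho$. We write $a\asymp b$ if $a/b$ lies between two positive constants.

\section{An outline of the argument}
\label{outline}
Let $f$ be a function on $\T$ and let $S(X)=\sum_{y\in X}f(y)$. For a configuration $Y$ of $N-1$ points,
\[ S(Y\cup\{x\})-S(Y\cup\{0\})=f(x)-f(0). \]
If the right hand side is much larger than the fluctuations of $S$, then $Y\cup\{x\}$ and $Y\cup\{0\}$ cannot both be typical. This is the mechanism of \cite{GP}.

We take for $f(y)$ the function $2\alpha\log(|y|/|y-x|)$, cut off at unit distance from $0$ and $x$. Then $f(x)-f(0)\approx4\alpha\log|x|$, while $S$ should be nearly Gaussian with variance $4K\alpha^2\log|x|$. Cauchy--Schwarz with the weights $e^{\pm S/2}$ suggests the bound $|x|^{-2\alpha+2K\alpha^2}$ for $g(x)$, and $\alpha=1/(2K)$ gives Haldane's exponent. This optimization is in the spirit of McBryan and Spencer \cite{MS}.

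To carry it out, we write $e^S=|G|^2$, where $G$ is a power series in the sums $p_k=\sum_j\zeta_j^k$ with $k\ge1$ only. The part of $G$ of degree $n$ has momentum exactly $2\pi n/L$, so the Landau condition bounds its norm by that of its gradient. The gradient involves only polynomials of lower degree, and an induction gives Gaussian bounds up to degree $N/A$, for a constant $A$. Beyond that degree the Landau condition is useless, and we truncate the series.

Theorem \ref{spec} rests on a monotonicity property. If the numbers $I_j$ are spread apart, the energy in the centre of mass frame can only increase. It is therefore enough to understand small perturbations of the ground state.

\section{Reduction to three estimates}
\label{reduction}
Besides Theorems \ref{rig} and \ref{spec}, we need the following estimate, which is proved in Section \ref{tolerance}.

\begin{proposition}
\label{overlap}
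For all $N\ge2$ we have $L\,\mathcal O_N^2\ge C^{-1}N^{1-1/(2K)}$.
\end{proposition}

\begin{proof}[\textbf{Proof of Theorems \ref{decay} and \ref{cond}}]
Let $G$ be as in Definition \ref{landau}. Testing the equation $H\Omega_N=E_0\Omega_N$ against $|G|^2\Omega_N$ gives, in the sense of quadratic forms,
\[ \langle G\Omega_N,(H-E_0)G\Omega_N\rangle=\E|\nabla G|^2=\Big(\frac{2\pi}L\Big)^2\E\sum_j\Big|\zeta_j\frac{\partial G}{\partial\zeta_j}\Big|^2 . \]
The function $G\Omega_N$ has momentum $2\pi n/L$. By Theorem \ref{spec}, the left hand side is at least $\frac{2\pi vn}L(1-\frac{Bn}N)\E|G|^2$. Since $vL/2\pi=N/K$, this is (\ref{L}), and Theorem \ref{decay} follows from Theorem \ref{rig}.

As $1/(2K)<1$, integration over $\T$ gives the upper bound in Theorem \ref{cond}. For the lower bound, translation invariance and Cauchy--Schwarz give
\[ N_0=\frac NL\int\Big(\int\Omega_N(x,Y)\d x\Big)^2\d Y\ge\frac NL\Big(\iint\Omega_N(x,Y)\,\Omega_{N-1}(Y)\d x\d Y\Big)^2=L\,\mathcal O_N^2 , \]
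and we apply Proposition \ref{overlap}.
\end{proof}

\section{Quantitative Rigidity}
\label{rigidity}
In this section $\Omega$ is any state satisfying the Landau condition. We fix $A=4B+8\sqrt K$.

\subsection{Comparison with Gaussian variables}
\label{fock}
We consider polynomials in formal variables $p_1,p_2,\dots$, where $p_k$ has degree $k$, and write $\partial_k=\partial/\partial p_k$. Such a polynomial is evaluated on a configuration by setting $p_k=\sum_j\zeta_j^k$. By translation invariance, homogeneous polynomials of different degrees are orthogonal with respect to $\E$.

For a partition $\tau=(\tau_1,\tau_2,\dots)$ with $m_k$ parts equal to $k$, let $p_\tau=\prod_ip_{\tau_i}$. We define two Hilbert norms, for both of which the $p_\tau$ are orthogonal:
\[ \|p_\tau\|_0^2=\prod_k(Kk)^{m_k}m_k!,\qquad \|p_\tau\|_*^2=w(\tau)\|p_\tau\|_0^2,\qquad w(\tau)=\exp\Big(\frac AN\sum_{i,j}\min(\tau_i,\tau_j)\Big). \]
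The first is the $L^2$ norm when the $p_k$ are independent complex Gaussians with variances $Kk$.

\begin{theorem}
\label{gauss}
Every polynomial $G$ of degree at most $N/A$ satisfies $\E|G|^2\le\|G\|_*^2$.
\end{theorem}

The proof is given in Section \ref{techproof}. For $G=p_k$ the argument is Feynman's single mode bound \cite{Fe}. For the circular ensembles of random matrix theory, comparisons of this type are due to Diaconis and Shahshahani \cite{DS} and to Jiang and Matsumoto \cite{JM}, who use Schur and Jack polynomials.

We record three elementary properties of the norms.

(N1) The adjoint of multiplication by $p_k$ for $\|\cdot\|_0$ is $Kk\,\partial_k$. Since $\sum_kkp_k\partial_k$ multiplies a homogeneous polynomial by its degree, we have $\sum_kKk^2\|\partial_kG\|_0^2\le n\|G\|_0^2$ whenever $\deg G\le n$.

(N2) The weight $w$ increases when a part is increased. Let $\tau$ be a partition of $n$ with a part $k$, and put $\sigma_k=\sum_j\min(k,\tau_j)\in[k,n]$. Removing that part lowers the double sum in $w$ by $2\sigma_k-k$. Hence
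\[ e^{A\sigma_k/N}\le\frac{w(\tau)}{w(\tau\setminus k)}\le e^{2An/N}. \]

(N3) Let $T$ and $\widetilde T$ be linear maps whose matrices in the basis $(p_\tau)$ satisfy $|T_{\tau'\tau}|\le\widetilde T_{\tau'\tau}$. Suppose that $w(\tau')\le b^2w(\tau)$ whenever $\widetilde T_{\tau'\tau}\ne0$. Then the operator norms satisfy $\|T\|_*\le b\|\widetilde T\|_0$. Indeed, for $G=\sum\gamma_\tau p_\tau$ a comparison of coefficients gives $\|TG\|_*\le b\,\|\widetilde T\sum|\gamma_\tau|w(\tau)^{1/2}p_\tau\|_0$.

Theorem \ref{gauss} survives conditioning on the position of one particle.

\begin{lemma}
\label{palm}
If $G$ has degree at most $n$, where $n\le N/A$, then for every $x\in\T$,
\[ N\int\Omega(x,Y)^2\,|G(Y\cup\{x\})|^2\d Y\le2\rho\,\|G\|_*^2 . \]
\end{lemma}

\begin{proof}
Call the left hand side $h(x)$. It is continuous, and $\int h(x)e^{2\pi ikx/L}\d x=\E[p_kG\,\overline G]$ for $k\ge1$. This vanishes for $k>n$, by the orthogonality of different degrees. Let $TG$ be the part of degree at most $n$ of $\sum_{k=1}^ne^{-2\pi ikx/L}p_kG$. Fourier inversion gives
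\[ L\,h(x)=N\,\E|G|^2+2\,\mathrm{Re}\,\E[TG\,\overline G]. \]
Let $\widetilde T$ be the map $T$ for $x=0$. For $\deg G'\le n$, property (N1) yields
\[ |\langle\widetilde TG,G'\rangle_0|\le\|G\|_0\sum_{k\le n}Kk\|\partial_kG'\|_0\le\sqrt K\,n\,\|G\|_0\|G'\|_0 . \]
By (N2) and (N3), $\|TG\|_*\le e\sqrt Kn\|G\|_*$. Theorem \ref{gauss} now gives $Lh(x)\le(N+2e\sqrt Kn)\|G\|_*^2\le2N\|G\|_*^2$.
\end{proof}

\subsection{The exponential of the linear statistic}
From now on assume $N\ge A$. Fix $x\in\T$ and put
\[ n=\lfloor N/A\rfloor,\qquad \alpha=\frac1{2K},\qquad \omega=e^{2\pi ix/L},\qquad R=1+n|1-\omega| . \]
For a finite configuration $X$ and $|z|<1$ define
\begin{equation}
\label{Gdef}
G^{\pm}_X(z)=\prod_j\Big(\frac{1-z\zeta_j}{1-z\overline\omega\zeta_j}\Big)^{\pm\alpha}=\exp\Big(\mp\alpha\sum_{k\ge1}\frac{1-\overline\omega^{\,k}}k\,p_kz^k\Big)=\sum_{m\ge0}G_m^\pm(X)\,z^m .
\end{equation}
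Each $G_m^\pm$ is a homogeneous polynomial of degree $m$ in the $p_k$. Its coefficients do not depend on the number of points of $X$.

\begin{lemma}
\label{growth}
We have $\sum_{m\le n}\|G_m^\pm\|_*^2\le CR^{2K\alpha^2}$.
\end{lemma}

\begin{proof}
Let $t_k=K\alpha^2|1-\omega^k|^2\le1/K$. Expanding the exponential, we get for either sign
\[ a_m:=\|G^\pm_m\|_*^2=\sum_{\tau\vdash m}w(\tau)\prod_k\frac{(t_k/k)^{m_k}}{m_k!} . \]
Multiply each term by $m=\sum_kkm_k$ and remove one part $k$. By (N2), and since $e^{2y}\le1+7y$ on $[0,1]$,
\[ m\,a_m\le\Big(1+\frac{7m}n\Big)\sum_{k=1}^mt_ka_{m-k}\qquad(1\le m\le n). \]
For $s>0$ let $\mathcal A(s)=\sum_{m\le n}a_me^{-ms}$ and $\Theta(s)=\sum_{k\ge1}t_ke^{-ks}$. The last inequality implies
\[ -\mathcal A'\le\Theta\mathcal A-\tfrac7n(\Theta\mathcal A)' . \]
We have $\Theta\le1/(Ks)$ and $-\Theta'\le1/(Ks^2)$. For $s\ge s_0:=14/(Kn)$ we thus have $7\Theta/n\le1/2$, and
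\[ -\frac{\mathcal A'}{\mathcal A}\le\frac{\Theta-7\Theta'/n}{1-7\Theta/n}\le\Theta+\frac C{ns^2} . \]
Integrate over $[s_0,\infty)$, noting that $\mathcal A(\infty)=1$:
\[ \log\mathcal A(s_0)\le\sum_k\frac{t_ke^{-ks_0}}k+C=2K\alpha^2\log\frac{|1-\omega e^{-s_0}|}{1-e^{-s_0}}+C\le2K\alpha^2\log R+C . \]
Finally, $\sum_{m\le n}a_m\le e^{14/K}\mathcal A(s_0)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{rig}}]
By Cauchy--Schwarz $g\le\rho$, which settles the case $N<A$. Let $N\ge A$.

\underline{Truncation.} Fix a smooth function $\chi$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. For $h(z)=\sum h_mz^m$ analytic in the unit disk and $|y|\le\pi$, let
\[ \Lambda_y(h)=\sum_{m\ge0}\chi(m/n)\,e^{imy}h_m . \]
Define the kernels
\[ \kappa(y)=\frac1{2\pi}\sum_{m\in\Z}\chi(2m/n)e^{-imy},\qquad \widetilde\kappa(y)=\frac1{2\pi}\sum_{m\in\Z}e^{m/n}\chi(m/n)e^{-imy}. \]
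By Poisson summation, both are bounded on $[-\pi,\pi]$ by $C_Mn(1+n|y|)^{-M}$, for every $M$. Since $G_Y^+G_Y^-=1$, every configuration $Y$ satisfies
\begin{equation}
\label{one}
\int_{-\pi}^\pi\Lambda_y(G_Y^+)\,\Lambda_y(G_Y^-)\,\kappa(y)\d y=\sum_{i,j\ge0}\chi\Big(\frac{2(i+j)}n\Big)G^+_i(Y)\,G_j^-(Y)=1 .
\end{equation}

\underline{The contribution of the missing particle.} By (\ref{Gdef}),
\[ G_Y^+=\beta^+\,G^+_{Y\cup\{x\}},\qquad G_Y^-=\beta^-\,G^-_{Y\cup\{0\}},\qquad \beta^\pm(z)=\Big(\frac{1-z}{1-\omega^{\pm1}z}\Big)^\alpha . \]
Therefore $\Lambda_y(G_Y^+)=Q_y^+(Y\cup\{x\})$ and $\Lambda_y(G_Y^-)=Q_y^-(Y\cup\{0\})$, where
\[ Q_y^\pm=\sum_{m\le n}\Lambda_y(z^m\beta^\pm)\,G_m^\pm . \]
Let $z=e^{-1/n+iy}$ with $y\in\R$, and let $D=1+n|y|$. Then $|1-z|\le D/n$ and $|1-\omega^{\pm1}z|\ge1/(2n)$. It follows that
\[ R/n\le1/n+|1-z|+|1-\omega^{\pm1}z|\le5D\,|1-\omega^{\pm1}z|, \]
so that $|\beta^\pm(z)|\le(5D^2/R)^\alpha$. We insert this in the formula
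\[ \Lambda_y(h)=\int_{-\pi}^\pi h\big(e^{-1/n+i(y+y')}\big)\,\widetilde\kappa(y')\d y' \]
and get $|\Lambda_y(z^m\beta^\pm)|\le C(1+n|y|)^{2\alpha}R^{-\alpha}$ for all $m\ge0$. By Lemma \ref{growth},
\begin{equation}
\label{Qbound}
\|Q_y^\pm\|_*\le C(1+n|y|)^{2\alpha}R^{-\alpha+K\alpha^2}.
\end{equation}

\underline{Conclusion.} Insert (\ref{one}) in the integral defining $g(x)$, and apply Cauchy--Schwarz in $Y$. Lemma \ref{palm} and (\ref{Qbound}) give
\[ g(x)\le2\rho\int_{-\pi}^\pi\|Q_y^+\|_*\|Q_y^-\|_*\,|\kappa(y)|\d y\le C\rho\,R^{-2\alpha+2K\alpha^2}=C\rho\,R^{-1/(2K)} . \]
For $|x|\le L/2$ we have $|1-\omega|\ge4|x|/L$. Since $n\ge N/(2A)$, we get $R\ge1+2\rho|x|/A$, and the theorem follows.
\end{proof}

\section{Estimates for the Bethe Roots}
\label{roots}
We return to the Lieb--Liniger gas. The facts in this section are standard (see \cite{KBI}). We include proofs because we need the error terms.

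For $a>0$ let $\K_af(x)=\frac1{2\pi}\int_{-a}^a\th'(x-y)f(y)\d y$. On bounded functions this operator has norm $\frac2\pi\arctan(a/c)<1$. The function $Z^a=\sum_{k\ge0}\K_a^k1$ is at least $1$ and increases with $a$. Hence the continuous function $M(a)=\frac1{2\pi}\int_{-a}^aZ^a$ satisfies
\begin{equation}
\label{mass}
M(a')-M(a)\ge(a'-a)/\pi\qquad(a'>a).
\end{equation}
In particular $q$ in (\ref{lieb}) is well defined and $q\le\pi\rho$. We write $\K=\K_q$. A solution of $f-\K f=h$ on $[-q,q]$ is always extended to $\R$ by the equation.

\begin{lemma}
\label{quad}
We have $\mu_N=q+O(1/N)$, and for every $h\in C^1(J)$,
\[ \frac1L\sum_jh(\mu_j)=\frac1{2\pi}\int_{-q}^qhZ+O\big(\|h\|_{C^1(J)}/N\big). \]
\end{lemma}

\begin{proof}
Let $Z_N=\xi'/L$ and $a=\mu_N$. The function $Z_N$ takes values in $[1,1+2\rho/c]$, and its integral between consecutive roots is $2\pi/L$. Hence the asserted formula holds with $q$ and $Z$ replaced by $a$ and $Z_N$. Taking $h=\th'(x-\cdot)$ gives $Z_N=1+\K_aZ_N+O(1/N)$, so $Z_N=Z^a+O(1/N)$. Taking $h=1$ gives $M(a)=\rho+O(1/N)$, so $a=q+O(1/N)$ by (\ref{mass}). Then $Z_N=1+\K Z_N+O(1/N)$, and therefore $Z_N=Z+O(1/N)$.
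\end{proof}

\begin{lemma}
\label{boundary}
If $h$ is smooth and $f-\K f=h$, then $Z(q)\big(f(q)-f(-q)\big)=\int_{-q}^qh'Z$.
\end{lemma}

\begin{proof}
Differentiation and an integration by parts give
\[ f'-\K f'=h'-\frac1{2\pi}\big(f(q)\,\th'(\cdot-q)-f(-q)\,\th'(\cdot+q)\big). \]
Multiply by $Z$ and integrate over $[-q,q]$. As $\K$ is symmetric and $Z-\K Z=1$, the left hand side becomes $f(q)-f(-q)$. As $Z$ is even, the right hand side becomes $\int h'Z-(f(q)-f(-q))(Z(q)-1)$.
\end{proof}

Let $f$ be the solution of $f-\K f=2x$, and put $V=f/Z$. This function is smooth and odd. Lemma \ref{boundary} gives $Z(q)f(q)=2\pi\rho$, that is,
\begin{equation}
\label{sound}
V(q)=2\pi\rho/K=v .
\end{equation}

\section{The Lower Edge of the Spectrum}
\label{spectrum}
For a non-decreasing vector $\nu\in\R^N$, let $\lambda(\nu)$ be the solution of (\ref{bethe}) with $I=I^0+\nu$. Denote its energy and momentum by $E(\nu)$ and $P(\nu)$, and write $|\nu|=\sum_j|\nu_j|$. The Bethe eigenstates correspond to the integer vectors $\nu$.

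\begin{lemma}
\label{markov}
If $\lambda_1<\dots<\lambda_N$, then $L\,\G(\lambda)^{-1}$ is a symmetric stochastic matrix, and it maps non-decreasing vectors to non-decreasing vectors.
\end{lemma}

\begin{proof}
For small $h>0$ the matrix $S=1-h(\G-L)$ is symmetric and stochastic. Moreover
\[ L\,\G^{-1}=\sum_{k\ge0}hL(1+hL)^{-k-1}S^k \]
is a convex combination of its powers. It remains to check that $S$ maps each step vector $\mathbf 1_{j>r}$ to a non-decreasing vector. The image has the entries
\[ h\sum_{l>r}\th'(\lambda_j-\lambda_l)\quad(j\le r),\qquad\qquad 1-h\sum_{l\le r}\th'(\lambda_j-\lambda_l)\quad(j>r). \]
Both expressions increase with $j$, because $\th'(x)$ decreases with $|x|$. For small $h$ the first is below $1/2$ and the second is above $1/2$.
\end{proof}

Define $u(\nu)=2L\,\G(\lambda(\nu))^{-1}\lambda(\nu)$. By Lemma \ref{markov} this vector is non-decreasing, and $\sum_ju_j(\nu)=2P(\nu)$. Differentiating (\ref{bethe}), we obtain
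\begin{equation}
\label{flow}
\frac{\mathrm d}{\mathrm dt}\lambda(t\nu)=2\pi\,\G^{-1}\nu,\qquad\quad \frac{\mathrm d}{\mathrm dt}E(t\nu)=\frac{2\pi}L\sum_ju_j(t\nu)\,\nu_j .
\end{equation}

\begin{lemma}
\label{velocity}
Let $\nu$ be non-decreasing, and put $\mathcal E(\nu)=E(\nu)-P(\nu)^2/N$.

\noindent(i) $\mathcal E(t\nu)$ is non-decreasing in $t\ge0$, and $\mathcal E(\nu)$ does not change when a constant vector is added to $\nu$.

\noindent(ii) If $|\nu|\le N$, then $u_j(\nu)=V(\mu_j)+O\big((1+|\nu|)/N\big)$ for all $j$.
\end{lemma}

\begin{proof}
(i) By (\ref{flow}), the derivative of $\mathcal E(t\nu)$ is $\frac{2\pi}L\big(\sum u_j\nu_j-\frac1N\sum u_j\sum\nu_j\big)$. This is non-negative by Chebyshev's sum inequality. Adding a constant vector to $\nu$ shifts all the roots equally, which preserves $\mathcal E$.

(ii) Write $\lambda=\lambda(\nu)$. By (\ref{flow}) and Lemma \ref{markov},
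\begin{equation}
\label{l1}
\sum_j|\lambda_j-\mu_j|\le2\pi|\nu|/L\le2\pi\rho .
\end{equation}
So the summation formula of Lemma \ref{quad} also holds for $\lambda$, with $3J$ in place of $J$. Let $V(\lambda)$ be the vector with entries $V(\lambda_j)$. Then
\begin{align*}
\frac1L\big(\G\,V(\lambda)\big)_j&=V(\lambda_j)+\frac1L\sum_l\th'(\lambda_j-\lambda_l)\big(V(\lambda_j)-V(\lambda_l)\big)\\
&=\big(VZ-\K(VZ)\big)(\lambda_j)+O(1/N)=2\lambda_j+O(1/N).
\end{align*}
Applying the stochastic matrix $L\G^{-1}$ gives $u_j=V(\lambda_j)+O(1/N)$. Now use (\ref{l1}) again.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{spec}}]
By completeness it suffices to consider Bethe eigenstates. The claim is trivial when $Bn\ge N$. By increasing $B$, we may therefore assume that $N$ is large and $n/N$ is small.

\underline{Small excitations.} Let $\nu$ be a non-decreasing integer vector with $1\le m:=|\nu|\le N$. If $\nu_j>0$ then $j>N-m$, so $\mu_j=q+O(m/N)$. If $\nu_j<0$ then likewise $\mu_j=-q+O(m/N)$. By (\ref{flow}), Lemma \ref{velocity}(ii) and (\ref{sound}), there is a constant $C_1$ such that
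\begin{equation}
\label{small}
E(\nu)-E_0\ge\frac{2\pi m}L\Big(v-\frac{C_1m}N\Big).
\end{equation}

\underline{Large excitations.} The vector $u(0)$ is non-decreasing and satisfies $u_{N+1-j}(0)=-u_j(0)$. By Lemma \ref{velocity}(ii), a fixed positive proportion of its entries exceed $v/2$. Hence there is a constant $b>0$ such that the mean of its last $r$ entries is at least $b$, for every $1\le r\le N/2$.

Let $\nu$ be non-decreasing with $\nu_{\lceil N/2\rceil}=0$. It is a non-negative combination of the vectors $\mathbf 1_{j>N-r}$ and $-\mathbf 1_{j\le r}$ with $r\le N/2$. Therefore $\sum_ju_j(0)\nu_j\ge b|\nu|$. By Lemma \ref{velocity}(ii) we can fix a positive constant $\eps\le\min(\frac13,\frac v{2C_1})$ such that $|u_j(t\nu)-u_j(0)|\le b/2$ whenever $t|\nu|\le\eps N$.

Suppose that $|\nu|>\eps N$, and take $t=\eps N/|\nu|<1$. Then (\ref{flow}) gives $E(t\nu)-E_0\ge\pi b\eps\rho$, while $|P(t\nu)|\le2\pi\rho$. By Lemma \ref{velocity}(i), for large $N$,
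\begin{equation}
\label{large}
\mathcal E(\nu)\ge\mathcal E(t\nu)\ge E_0+b\eps\rho .
\end{equation}

\underline{Conclusion.} Let $\nu$ be a non-decreasing integer vector with $\sum_j\nu_j=n\le\eps N$. Put $s=\nu_{\lceil N/2\rceil}$ and $m=\sum_j|\nu_j-s|$.

If $m>\eps N$, we apply (\ref{large}) to $\nu-s$. This gives $E(\nu)-E_0\ge b\eps\rho$, which exceeds $vP=2\pi v\rho\,n/N$ when $n/N$ is small.

If $m\le\eps N$, then $|n-sN|\le m$ forces $s=0$, and so $m=|\nu|\ge n$. The right hand side of (\ref{small}) increases with $m$ on $[0,\eps N]$. Hence $E(\nu)-E_0\ge P(v-C_1n/N)$.
\end{proof}

\section{Tolerance: the Overlap of the Ground States}
\label{tolerance}
In this section we prove Proposition \ref{overlap}. As in Section \ref{ffsec}, $\lambda$ denotes the roots of $\Omega_{N-1}$, so that $\xi_\lambda(\lambda_k)=2\pi(k-N/2)$. Since $\mathcal O_N>0$, we may assume that $N$ is large. The letters $a,b$ will run over all the $2N-1$ roots, with the signs $\eps_{\mu_j}=1$ and $\eps_{\lambda_k}=-1$.

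\subsection{Interlacing and the shift function}
Define
\[ y(x)=\frac{\xi(x)}{2\pi}+\frac{N+1}2,\qquad \phi(x)=\frac12+\frac{\xi(x)-\xi_\lambda(x)}{2\pi}=\frac12+\frac1{2\pi}\sum_a\eps_a\th(x-a), \]
and put $\phi_k=\phi(\lambda_k)$. The Bethe equations say that
\begin{equation}
\label{count}
y(\mu_j)=j,\qquad y(\lambda_k)=k+\phi_k .
\end{equation}

\begin{lemma}
\label{interlace}
We have $\mu_k<\lambda_k<\mu_{k+1}$ for all $k$. On $J$, the function $\phi$ takes values in a compact subset of $(0,1)$ which does not depend on $N$.
\end{lemma}

\begin{proof}
Suppose that $\mu_k\le\lambda_k\le\mu_{k+1}$ for all $k$. Then $\sum_a\eps_a\th(x-a)$ is an alternating sum of a monotone sequence, so it lies between $\th(x-\mu_N)$ and $\th(x-\mu_1)$. For $x\in J$ its modulus is at most $\th(2\pi\rho)<\pi$. This gives the claim about $\phi$, and by (\ref{count}) the interlacing is strict.

Consequently, for fixed $N$ and $L$, the set of values of $1/c\in[0,\infty)$ for which the roots interlace is open and closed. It contains $0$, where $\phi\equiv1/2$.
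\end{proof}

By interlacing, every $h\in C^1(J)$ satisfies
\begin{equation}
\label{alt}
\Big|\sum_a\eps_ah(a)\Big|\le\sup_J|h|+2\pi\rho\,\sup_J|h'| .
\end{equation}
In particular $\phi'$ is bounded uniformly in $N$, and so $|\phi_k-\phi_l|\le C|k-l|/N$.

\begin{lemma}
\label{edge}
Both $\phi_1$ and $1-\phi_{N-1}$ are equal to $\frac1{2\sqrt K}+O(1/N)$.
\end{lemma}

\begin{proof}
Since $y''/y'$ is bounded, (\ref{count}) gives $\lambda_k-\mu_k=\phi_k(\mu_{k+1}-\mu_k)+O(N^{-2})$. Hence, uniformly in $x$,
\begin{align*}
\sum_a\eps_a\th(x-a)&=\th(x-\mu_N)+\sum_{k<N}\th'(x-\mu_k)(\lambda_k-\mu_k)+O(1/N)\\
&=\th(x-q)+2\pi\,\K\phi(x)+O(1/N).
\end{align*}
Therefore $\phi=F+O(1/N)$, where $F-\K F=\frac12+\frac1{2\pi}\th(\cdot-q)$. Both sets of roots are symmetric, so $\phi(x)+\phi(-x)=1$, and thus $F(q)+F(-q)=1$. Lemma \ref{boundary} gives $Z(q)(F(q)-F(-q))=Z(q)-1$. It follows that $F(-q)=1-F(q)=1/(2Z(q))$. It remains to note that $\lambda_{N-1}=-\lambda_1=q+O(1/N)$.
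\end{proof}

\subsection{The determinant}
By interlacing, the residues $r_j$ of $W$ are positive. Their sum is $1$. Put
\[ D(x)=\sum_lr_l\,\th'(x-\mu_l)=-2\,\mathrm{Im}\,W(x+ic). \]
Since $\arg(x+ic)=\frac\pi2-\frac12\th(x)$, we have $\arg W(x+ic)=\pi\phi(x)-\pi$. Hence
\begin{equation}
\label{Dsin}
D(x)=2\,|W(x+ic)|\,\sin\pi\phi(x).
\end{equation}
Let $k_-$ and $k_+$ be the minimum and the maximum of $\th'$ on $2J$. On $J$ we have $k_-\le D\le k_+$ and $|D'|\le C$.

\begin{lemma}
\label{det}
We have $|\det U|\ge C^{-1}\prod_{j=1}^ND(\mu_j)$.
\end{lemma}

\begin{proof}
Write $D_j=D(\mu_j)$ and $\th'_{jk}=\th'(\mu_j-\mu_k)$. Consider the $N\times N$ matrices
\[ M_{jk}=\delta_{jk}D_j-r_j\th'_{jk},\qquad M'_{jk}=M_{jk}+r_j\th'_{Nk} . \]
The last row of $M'$ is $(0,\dots,0,D_N)$ and its upper left block is $-U$. So $\det M'=D_N\det(-U)$. On the other hand $Mr=0$ and $M'r=D_Nr$, and the two matrices induce the same map on $\R^N/\R r$. Therefore $\det(-U)$ is the product of the other $N-1$ eigenvalues of $M$. This is the sum of the principal minors of $M$ of order $N-1$.

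We have $M^{\mathsf T}=\mathrm{diag}(D_j)(1-\Pi)$, where $\Pi_{jk}=\th'_{jk}r_k/D_j$ is a stochastic matrix. The function $\th'$ is positive definite, so $\Pi$ is conjugate, by a diagonal matrix, to a positive semidefinite matrix. Thus its eigenvalues lie in $[0,1]$, and the principal minors of $1-\Pi$ are non-negative.

Let $\gamma=k_-/k_+$. Since $\Pi_{jk}\ge\gamma r_k$, Doeblin's bound shows that all eigenvalues of $\Pi$ but one are at most $1-\gamma$. Also $\mathrm{tr}\,\Pi\le1/\gamma$. As $1-s\ge e^{-s/\gamma}$ on $[0,1-\gamma]$, the principal minors of $1-\Pi$ of order $N-1$ add up to at least $e^{-1/\gamma^2}$. We conclude that $\det(-U)\ge e^{-1/\gamma^2}k_+^{-1}\prod_jD_j$.
\end{proof}

\subsection{The Cauchy product}
We estimate $\mathcal C(\mu,\lambda)$ by passing to the variable $y$, a device which goes back to Slavnov \cite{Sl}.

\begin{lemma}
\label{cauchy}
We have
\[ \mathcal C(\mu,\lambda)\,\frac{\prod_k(2\sin\pi\phi_k)^2}{\prod_a\xi'(a)}\asymp\frac1L\,N^{1-\phi_1^2-(1-\phi_{N-1})^2}. \]
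\end{lemma}

\begin{proof}
Note that $\mathcal C(\mu,\lambda)=\prod_{a\ne b}|a-b|^{\eps_a\eps_b}$, the product being over ordered pairs. Let $\mathcal C^*$ be the same product formed with the points $y(a)$. Put
\[ d(x,x')=\frac1L\int_0^1\xi'\big(x'+s(x-x')\big)\d s,\qquad\text{so that}\qquad |a-b|=\frac{2\pi\,|y(a)-y(b)|}{L\,d(a,b)} . \]
The function $\log d$ is bounded in $C^2(J\times J)$, uniformly in $N$. Applying (\ref{alt}) in each variable gives $\sum_{a,b}\eps_a\eps_b\log d(a,b)=O(1)$, where the diagonal is included. Since $\sum_a\eps_a=1$, we obtain
\[ \mathcal C(\mu,\lambda)\asymp\frac{\mathcal C^*}L\prod_a\frac{\xi'(a)}{2\pi}. \]
The left hand side in the lemma is therefore comparable to $X^2/L$, where
\[ X=\sqrt{\mathcal C^*}\,\prod_k\frac{\sin\pi\phi_k}\pi . \]

For $1\le k\le N-1$ write $k'=N-k$. By Euler's reflection formula,
\[ \prod_{j=1}^N|k+\phi_k-j|=\frac{\sin\pi\phi_k}\pi\,\Gamma(k+\phi_k)\,\Gamma(k'+1-\phi_k). \]
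The Vandermonde determinants of $1,\dots,N$ and of $1,\dots,N-1$ are $\prod_k\Gamma(k'+1)$ and $\prod_k\Gamma(k)$. Hence, by (\ref{count}),
\[ X=\prod_{k<l}\Big(1+\frac{\phi_l-\phi_k}{l-k}\Big)\cdot\prod_k\frac{\Gamma(k)\,\Gamma(k'+1)}{\Gamma(k+\phi_k)\,\Gamma(k'+1-\phi_k)} . \]
The difference quotients are $O(1/N)$. So, up to $O(1)$, the logarithm of the first product is
\[ \sum_k\phi_k\Big(\sum_{i=1}^{k-1}\frac1i-\sum_{i=1}^{k'-1}\frac1i\Big)=\sum_k\phi_k\Big(\log\frac k{k'}-\frac1{2k}+\frac1{2k'}\Big)+O(1). \]
Uniformly in $s\in[0,1]$ we have $\log\frac{\Gamma(k+s)}{\Gamma(k)}=s\log k-\frac{s(1-s)}{2k}+O(k^{-2})$. So the logarithm of the second product is
\[ \sum_k\Big(-\phi_k\log\frac k{k'}+\phi_k(1-\phi_k)\Big(\frac1{2k}+\frac1{2k'}\Big)\Big)+O(1). \]
We add these and use $\phi_k=\phi_1+O(k/N)=\phi_{N-1}+O(k'/N)$. The result is
\[ 2\log X=\sum_k\Big(-\frac{\phi_k^2}k+\frac{1-(1-\phi_k)^2}{k'}\Big)+O(1)=\big(1-\phi_1^2-(1-\phi_{N-1})^2\big)\log N+O(1). \qedhere \]
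\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{overlap}}]
We go through the factors in (\ref{ff}). In the product $\prod_a|W(a+ic)|=\prod_{a,b}|a-b+ic|^{-\eps_b}$, the pairs with $\eps_a\ne\eps_b$ cancel. It follows that the first fraction in (\ref{ff}) equals
\[ c^{-1}\prod_a|W(a+ic)|^{-1}. \]
Next, apply (\ref{alt}) to $\log D$ and to $\log(2\sin\pi\phi)$. Together with Lemma \ref{det} and (\ref{Dsin}), this gives
\[ C(\det U)^2\ge\prod_jD(\mu_j)^2\asymp\prod_aD(a)\asymp\prod_a|W(a+ic)|\cdot\prod_k(2\sin\pi\phi_k)^2 . \]
The Gaudin matrices are positive definite, and $\xi_\lambda'=\xi'-2\pi\phi'\le(1+C/N)\,\xi'$. By Hadamard's inequality,
\[ \det\G(\mu)\det\G(\lambda)\le\prod_j\xi'(\mu_j)\prod_k\xi_\lambda'(\lambda_k)\le C\prod_a\xi'(a). \]
Thus $\mathcal O_N^2$ is at least a constant times the quantity in Lemma \ref{cauchy}. By Lemma \ref{edge}, the exponent of $N$ there is $1-\frac1{2K}+O(1/N)$.
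\end{proof}

\section{Proof of Theorem \ref{gauss}}
\label{techproof}
We use the notation of Section \ref{fock}. Different degrees are orthogonal on both sides of the inequality. So we may assume that $G=\sum_\tau\gamma_\tau p_\tau$ is homogeneous of degree $n\le N/A$. We argue by induction on $n$, the case $n=0$ being trivial.

We have $\zeta_j\,\partial G/\partial\zeta_j=\sum_kk\zeta_j^k\,\partial_kG$. Taking the squared modulus and summing over $j$, we get
\[ \sum_j\Big|\zeta_j\frac{\partial G}{\partial\zeta_j}\Big|^2=N\sum_kk^2|\partial_kG|^2+2\,\mathrm{Re}\sum_ll\,T_lG\cdot\overline{\partial_lG},\qquad T_l=\sum_{k>l}k\,p_{k-l}\,\partial_k . \]
The polynomials $\partial_lG$ and $T_lG$ have degree less than $n$. The Landau condition, Cauchy--Schwarz and the induction hypothesis therefore give
\begin{equation}
\label{induct}
\frac{Nn}K\Big(1-\frac{Bn}N\Big)\E|G|^2\le N\sum_kk^2\|\partial_kG\|_*^2+2\sum_{l\le n}l\,\|T_lG\|_*\|\partial_lG\|_* .
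\end{equation}

\underline{The first sum.} From the definition of the norm,
\[ K\sum_kk^2\|\partial_kG\|_*^2=\sum_\tau|\gamma_\tau|^2\|p_\tau\|_*^2\sum_i\tau_i\,\frac{w(\tau\setminus\tau_i)}{w(\tau)} . \]
We bound the inner sum using (N2) and the inequality $e^{-y}\le1-y/2$ on $[0,1]$. It is at most
\[ n-\frac A{2N}\sum_{i,j}\tau_i\min(\tau_i,\tau_j)\le n-\frac A{2N}\sum_{i,j:\,\tau_j\le\tau_i}\tau_i\tau_j\le n-\frac{An^2}{4N}. \]
Hence
\begin{equation}
\label{first}
\sum_kk^2\|\partial_kG\|_*^2\le\frac nK\Big(1-\frac{An}{4N}\Big)\|G\|_*^2 .
\end{equation}

\underline{The second sum.} For any polynomials $G',G''$ of degree at most $n$, property (N1) gives
\[ |\langle T_lG',G''\rangle_0|\le\sum_{k>l}K\,k(k-l)\,\|\partial_kG'\|_0\,\|\partial_{k-l}G''\|_0\le n\,\|G'\|_0\|G''\|_0 . \]
The map $T_l$ has a non-negative matrix and only lowers parts. By (N2) and (N3), $\|T_lG\|_*\le n\|G\|_*$. By Cauchy--Schwarz and (\ref{first}), $\sum_{l\le n}l\|\partial_lG\|_*\le nK^{-1/2}\|G\|_*$.

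Altogether, the right hand side of (\ref{induct}) is at most
\[ \frac{Nn}K\Big(1-\frac{An}{4N}+\frac{2\sqrt K\,n}N\Big)\|G\|_*^2=\frac{Nn}K\Big(1-\frac{Bn}N\Big)\|G\|_*^2 , \]
by the choice of $A$. Since $Bn/N\le1/4$, we may cancel the common factor and obtain $\E|G|^2\le\|G\|_*^2$. \qed

\end{document}
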